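\documentclass{amsart}
\usepackage{mathtools,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\Ci}{Ci}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bE}{\mathbf{E}_1}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\diff}{\partial}
\newcommand{\eps}{\varepsilon}
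\newcommand{\ip}[1]{\langle #1\rangle}

\allowdisplaybreaks
\numberwithin{equation}{section}

\title[Sharp Large-Time Asymptotics for KP I]{Sharp Large-Time Asymptotics for the Kadomtsev-Petviashvili I Equation with Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the leading large-time asymptotics of solutions of the KP I equation for all integrable initial data of finite energy, with no smallness assumption. The leading term is explicit and of order $t^{-1}$. Away from a compact set of exceptional velocities, it is valid uniformly, both across the transition region and out to spatial infinity. The solution decays like $t^{-1}$ in the supremum norm if and only if the exceptional set is empty. The proof rests on a formula for the solution in which the initial data enter directly.
\end{abstract}

\maketitle
\tableofcontents

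\section{Introduction}

This paper describes the pointwise behavior at large times of solutions of the Kadomtsev-Petviashvili I (KP I) equation
\begin{equation}\label{KP}
\left\{
\begin{aligned}
u_t+6uu_x+u_{xxx}&=3\diff_x^{-1}u_{yy},\\
u(0,x,y)&=u_0(x,y),
\end{aligned}\right.
\end{equation}
for real initial data of any size. The equation is integrable, with Lax operator $i\diff_y+\diff_x^2+u$. Its inverse scattering theory was developed by Manakov \cite{Man} and by Fokas and Ablowitz \cite{FA}, who related the lump solutions to homogeneous solutions of the direct scattering problem. Zhou \cite{Zhou} gave a rigorous treatment by means of a nonlocal Riemann-Hilbert problem.

We work in the energy space $\bE$ of real functions with $u,\,u_x,\,\diff_x^{-1}u_y\in L^2(\R^2)$, which embeds in $L^2\cap L^6$. Ionescu, Kenig and Tataru \cite[Theorem 1.1]{IKT} proved the following. If $\diff_x^ju_0\in\bE$ for all $j$, then \eqref{KP} has a unique solution with $\diff_x^ju\in C(\R;\bE)$ for all $j$. The solution map extends continuously from $\bE$ to $C([0,T];\bE)$ for every $T$, and mass and energy are conserved. By the solution of \eqref{KP} we always mean this one.

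The large-time behavior depends on the velocity $(\zeta,\eta)=(x/t,y/t)$. Put
\[
a=\frac1{12}\Big(\zeta-\frac{\eta^2}{12}\Big),\qquad k_0=\frac{\eta}{12},\qquad k_\pm=k_0\pm\sqrt{-a},
\]
where $\sqrt{-a}=i\sqrt a$ if $a>0$. The numbers $k_\pm$ are the critical points of the phase $k\zeta-k^2\eta+4k^3$. Linear waves propagate in the region $a<0$, and the critical points coalesce on the parabola $a=0$.

Manakov, Santini and Takhtajan \cite{MST} derived formally, for small data and $a=-r^2<0$, an asymptotic formula of the form $t^{-1}\real(f(\zeta,\eta)e^{16itr^3})$. The rigorous result closest to ours is due to Donmazov, Liu and Perry \cite[Theorem 1.1]{DLP}. They take $u_0$ in a weighted Sobolev space contained in $\bE\cap L^1$ and impose three smallness conditions, the first of which implies $\|u_0\|_{L^1_yL^\infty_x}<1$. For fixed $0<\delta\le1$ they obtain
\begin{equation}\label{DLP.est}
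u(t,x,y)=\begin{cases} o(t^{-1}),&a>\delta,\\ O(t^{-2/3}),&|a|\le\delta,\\ O(t^{-1}),&a<-\delta,\end{cases}
\end{equation}
and they leave the leading term open.

By PDE methods, Hayashi and Naumkin \cite{HN} and Harrop-Griffiths, Ifrim and Tataru \cite{HIT} proved $t^{-1}$ decay of $u_x$ for small localized data. The first of these papers gives asymptotics for $u_x$, and the second proves scattering in $L^2$. For large data, Mendez, Mu\~noz, Poblete and Pozo \cite{MMPP} proved local decay by virial estimates. For KP II, see Kiselev \cite{Kis} and Wu \cite{Wu} for small-data asymptotics, and Chen \cite{Chen} for large-data scattering in $L^2$.

We remove the smallness conditions and the weights from \eqref{DLP.est}, replace $t^{-2/3}$ by $t^{-1}$, compute the leading term, and determine exactly where $t^{-1}$ decay fails. To state the result we need some kernels on $\R^2\times\R^2$. Write $(X,Y)=\bx_1-\bx_2$ for the difference of their arguments, let $e_k(x,y)=e^{ikx-ik^2y}$, and set
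\begin{equation}\label{Kg.def}
K_I=\frac1{2\pi}\int_Ie_k(X,Y)\,dk,\qquad
g_k=\frac{i\sgn Y}{2\pi}\int_{pY<0}e^{ipX-ip(p+2k)Y}\,dp
\end{equation}
for intervals $I\subset\R$ and $\imag k\ge0$. Thus $K=K_\R$ is the free Schr\"odinger kernel, and the analytic scattering solution of \cite{Zhou} solves $\mu^+=1+g_k*(u_0\mu^+)$. Write $u_0=\varsigma V^2$ with $V\geq0$ and $\varsigma=\pm1$, and let
\[
N(k)=\varsigma-Vg_kV,\qquad \calZ=\{k:\ \imag k\ge0,\ N(k)\text{ is not invertible on }L^2(\R^2)\}.
\]
So $\calZ$ consists of the eigenvalues and the real spectral singularities of the direct problem. The set of \emph{exceptional velocities} is
\[
\calE=\{(\zeta,\eta):a\ge0,\ k_+\in\calZ\}=\{(12|k|^2,12\real k):k\in\calZ\}.
\]
Next let $n_\pm=(\mp i,1)^T$ and, for $-\infty\le k\le l\le\infty$,
\begin{gather}
S=\varsigma\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
H^0=\frac K2\begin{pmatrix}1&i\sgn Y\\ i\sgn Y&-1\end{pmatrix},\notag\\
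H_{k,l}=H^0-\tfrac12n_-n_-^*K_{(-\infty,k)}-\tfrac12n_+n_+^*K_{(l,\infty)},\qquad M_{k,l}=S-VH_{k,l}V.\label{Hkl}
\end{gather}
The operator $M_{k,l}$ acts on $L^2(\R^2;\C^2)$. We will see that it is invertible unless $k=l\in\calZ$. The amplitude and the profile of the leading term are
\begin{equation}\label{AF.def}
A(k,l)=\frac i2\ip{Vn_-e_k,\,M_{k,l}^{-1}Vn_+e_l},\qquad F=(\Ai\Bi+i\Ai^2)'.
\end{equation}

\begin{theorem}\label{thm:main}
Let $u_0\in\bE\cap L^1(\R^2)$ and let $u$ be the solution of \eqref{KP}. Then $\calE$ is compact, and $A(k_-,k_+)$ extends from $\{a\le0\}\setminus\calE$ to a continuous function $A$ on $\R^2\setminus\calE$ that vanishes at infinity. For any such extension the following hold as $t\to+\infty$.
\begin{enumerate}[\upshape(i)]
\item Uniformly for $(\zeta,\eta)$ in any closed subset of $\R^2$ disjoint from $\calE$,
\begin{equation}\label{main.asy}
u(t,x,y)=\frac1{6t}\real\Big[A\,F\big((12t)^{2/3}a\big)\Big]+o(t^{-1}).
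\end{equation}
\item If $\Omega$ is a neighborhood of a point of $\calE$, then $t\sup_{(\zeta,\eta)\in\Omega}|u(t,x,y)|\to\infty$.
\end{enumerate}
In particular, $\|u(t)\|_{L^\infty}=O(t^{-1})$ if and only if $\calZ=\emptyset$, and then \eqref{main.asy} holds uniformly on $\R^2$. This is the case whenever $\|u_0\|_{L^1_yL^\infty_x}<1$.
\end{theorem}

\begin{proof}
Part (ii) is Theorem \ref{thm:exc}. By Lemmas \ref{lem:Z} and \ref{lem:Mkl}, $\calE$ is closed and $A$ is continuous on $\{a\le0\}\setminus\calE$. By Theorem \ref{thm:reg}(b), $tu\to0$ as $t\to\infty$ and $(\zeta,\eta)\to\infty$. In view of (ii) this shows that $\calE$ is bounded, and in view of Theorem \ref{thm:reg}(a) it shows that $A\to0$ at infinity. Tietze's theorem gives the extension. Since $F$ is bounded and $F(+\infty)=0$, part (i) now follows from Theorem \ref{thm:reg}. The last assertion is in Lemma \ref{lem:Z}.
\end{proof}

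\begin{remark}
The set $\calE$ never meets the region $a<0$. So for \emph{every} $u_0\in\bE\cap L^1$ we have, uniformly for $a=-r^2\le-\delta$,
\begin{equation}\label{MST.form}
u(t,x,y)=\frac1{6\pi t}\imag\big(A(k_-,k_+)e^{16itr^3}\big)+o(t^{-1}),
\end{equation}
which is the form predicted in \cite{MST}. To first order in $u_0$, $A(k,l)$ is the Fourier integral $\int u_0\overline{e_k}e_l$. Formula \eqref{A.diag} gives its value on the parabola.
\end{remark}

\begin{remark}
Both alternatives occur. The data of \cite{DLP} have $\calZ=\emptyset$. On the other hand, if the energy $E=\int\frac12u_x^2+\frac32(\diff_x^{-1}u_y)^2-u^3$ is negative, then $\|u(t)\|_\infty\ge|E|/\|u_0\|_2^2$, so $\calZ\neq\emptyset$. We do not describe the shape of the solution at the exceptional velocities, and we give no rate for the error in \eqref{main.asy}.
\end{remark}

The proof does not use the Riemann-Hilbert problem. We show instead that $u$ is given by the resolvent of a $2\times2$ operator, built from $\Ai$ and $\Bi$, in which $u_0$ appears as a potential (Theorem \ref{thm:formula}). Formulas of this direct kind were found by G\'erard \cite{Ger} for the Benjamin-Ono equation and by Quastel and Rodriguez \cite{QR} for KP II. Theorem \ref{thm:formula} is a KP I counterpart of the latter; compare \cite[Remark 1.2]{QR}, where it is noted that their scalar construction does not appear to carry over. The algebra that produces solutions of KP from such operators is the dressing method of Zakharov and Shabat \cite{ZS}; see also \cite{PS}. We identify the solution by analytic continuation in the size of the data. A similar device is used for KP II in \cite{Chen}.

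The paper is organized as follows. In \S\ref{sec:scatt} we study $N(k)$ and $M_{k,l}$. In \S\ref{sec:green} we define and estimate the Airy Green's function, and in \S\ref{sec:recon} we prove the formula for $u$. The asymptotics are proved in \S\ref{sec:asy}. Appendix \ref{app:airy} contains the oscillatory integral estimates, and Appendix \ref{app:an} proves that smooth solutions depend analytically on the size of the data.

\subsection{Notation}
Inner products are antilinear in the first argument, $fg^*$ is the operator $h\mapsto\ip{g,h}f$, and $\ip z=(1+z^2)^{1/2}$. A kernel and its integral operator have the same name. We put $\Ci_\pm=\Bi\pm i\Ai$ and
\[
\Phi=(\Ai,\Bi)^T=\tfrac12(n_+\Ci_++n_-\Ci_-),\qquad \omega(z)=\tfrac23\max(z,0)^{3/2}.
\]
Finally $\calV=L^2\cap L^6(\R^2)$. The maps $u_0\mapsto V$ and $u_0\mapsto\varsigma V$ are continuous from $L^1\cap L^3$ to $\calV$. Unless more is stated, $u_0$ is any real function in $L^1\cap L^3$.

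\section{Scattering Solutions}\label{sec:scatt}

We call a kernel $\calK$ \emph{admissible} with constant $C$ if $|\calK|\le C|Y|^{-1/2}$ and
\begin{equation}\label{adm}
\|V_1\calK V_2\|_{L^2\to L^2}\le C\|V_1\|_\calV\|V_2\|_\calV
\end{equation}
for bounded $V_1,V_2$ of compact support. Then $V_1\calK V_2$ is defined for all $V_1,V_2\in\calV$ by continuity. By H\"older's inequality, \eqref{adm} holds if $\calK$ is a sum of operators that are bounded from $L^p$ to $L^q$ for some $p\le3/2$ and $q\ge3$.

\begin{lemma}\label{lem:adm}
\begin{enumerate}[\upshape(i)]
\item Suppose $|\calK_n|\le C|Y|^{-1/2}$ and $\calK_n\to\calK$ a.e. Let $1<p\le q<\infty$ with $1/p-1/q<1/2$. On bounded sets, $\calK$ is compact from $L^p$ to $L^q$ and $\calK_n\to\calK$ in operator norm.
\item If moreover the $\calK_n$ are uniformly admissible, then $\calK$ is admissible, $V\calK V$ is compact, and $V\calK_nV\to V\calK V$ in norm.
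\item If $\calK$ is admissible and supported in $\{Y>0\}$ or in $\{Y<0\}$, then $\varsigma-V\calK V$ is invertible.
\end{enumerate}
\end{lemma}

\begin{proof}
By Young's inequality the part $|Y|<h$ has norm tending to zero with $h$, uniformly in $n$. The remaining kernels are bounded, so dominated convergence gives (i). Part (ii) follows by truncating $V$. For (iii), cut the plane into finitely many horizontal strips on each of which $V$ has small norm in $\calV$. Then $\varsigma-V\calK V$ is block triangular with invertible diagonal blocks.
\end{proof}

For fixed $Y$, the kernels $K_I$ and $g_k$ are Fourier multipliers in $X$ of norm at most one, and they are $O(|Y|^{-1/2})$ by van der Corput's lemma. Interpolation and the Hardy-Littlewood-Sobolev inequality give the Strichartz bound $L^{6/5}\to L^6$. Hence $\one_{\pm Y>0}K_I$ and $g_k$ are uniformly admissible. Note that $VK_IV\ge0$.

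\begin{lemma}\label{lem:Z}
The set $\calZ$ is closed and contains no real interval, and $N(k)^{-1}$ is meromorphic in $\imag k>0$. If $\|u_0\|_{L^1_yL^\infty_x}<1$, then $\calZ=\emptyset$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:adm}, $Vg_kV$ is compact, norm continuous for $\imag k\ge0$ and analytic for $\imag k>0$. It tends to zero as $\imag k\to\infty$, since $|g_k|\le(4\pi|Y|\imag k)^{-1}$. So the analytic Fredholm theorem applies. Near a real point, write $Vg_kV$ as a fixed operator of finite rank plus an operator of small norm. There $\calZ$ is the zero set of a determinant that is analytic in a half-disc, continuous up to the boundary, and not identically zero. By Schwarz reflection it cannot vanish on an interval. Finally, the multiplier bound gives $\|Vg_kV\|\le\|u_0\|_{L^1_yL^\infty_x}$.
\end{proof}

Large data are handled by the following observation. If $P_1,P_2\ge0$, then
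\begin{equation}\label{block}
\begin{pmatrix}-P_1&N^*\\N&P_2\end{pmatrix}\binom{h_1}{h_2}=0
\quad\Longrightarrow\quad P_1h_1=P_2h_2=Nh_1=N^*h_2=0.
\end{equation}
Indeed, $\ip{h_1,P_1h_1}=\ip{Nh_1,h_2}=-\ip{P_2h_2,h_2}$, so both sides vanish.

\begin{lemma}\label{lem:Mkl}
The operator $M_{k,l}$ is norm continuous in $(k,l)$. It is invertible if $-\infty\le k<l\le\infty$. For real $k$, $M_{k,k}$ is invertible if and only if $k\notin\calZ$.
\end{lemma}

\begin{proof}
Continuity follows from Lemma \ref{lem:adm}. For any real $m\in[k,l]$, $M_{k,l}$ has the form \eqref{block} with
\begin{gather*}
P_1=\tfrac12VK_{(k,l)}V,\qquad P_2=VKV-P_1\ge\tfrac12VKV,\\
N=e_mN(m)\overline{e_m}+\tfrac i2V\big(K_{(k,m)}-K_{(m,l)}\big)V .
\end{gather*}
If $k=l$, then $P_1=0$ and the claim is clear. If $k<l$, it suffices to show that any $h$ in the kernel vanishes. From $P_2h_2=0$ we get $VK_IVh_2=0$ for every $I$. So $N^*h_2=0$ reads $\varsigma h_2=iV\one_{Y>0}KVh_2$, and $h_2=0$ by Lemma \ref{lem:adm}(iii). From $P_1h_1=Nh_1=0$ we get $N(m)\overline{e_m}h_1=0$ for every $m\in(k,l)$. Hence $h_1=0$ by Lemma \ref{lem:Z}.
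\end{proof}

\section{Estimates on the Airy Green's Function}\label{sec:green}

\subsection{Definition}
Fix $t>0$ and $(x,y)$. Let $\lambda=(12t)^{-1/3}$, and for $\bx'=(x',y')$ put
\[
v=\lambda^2(y-y'),\quad z=\lambda(x-x')-v^2,\quad \vartheta=vz+\tfrac13v^3,\quad \varphi(\bx')=\lambda e^{-i\vartheta}\Phi(z).
\]
The components of $\varphi$ are contour integrals in $k$ of $e^{-i(k(x-x')-k^2(y-y')+4k^3t)}$, so
\begin{equation}\label{phi.eq}
\varphi_y=-i\varphi_{xx},\qquad \varphi_t=-4\varphi_{xxx}.
\end{equation}
Write $\varphi^{x''}$ for $\varphi$ with $x$ replaced by $x''$. For $Y\ne0$ we define, as an improper integral,
\begin{equation}\label{G.def}
G(\bx_1,\bx_2)=H^0-\frac12\int_{-\infty}^x\varphi^{x''}(\bx_1)\varphi^{x''}(\bx_2)^*\,dx''.
\end{equation}
This kernel is Hermitian. To compensate for the growth of $\Bi$, we introduce the weight $W=\operatorname{diag}(e^{\omega(z)},e^{-\omega(z)})$, which satisfies $WSW=S$, and set
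\[
H=WGW,\qquad \phi=W\varphi,\qquad \phi'=\lambda^2e^{-i\vartheta}W\Phi'(z),\qquad w=\ip z^{1/4}.
\]
Then $|\phi|\lesssim\lambda w^{-1}$ and $|\phi'|\lesssim\lambda^2w$.

A subscript $j=1,2$ on $v,z,\vartheta,\omega,w,W$ means evaluation at $\bx_j$. Let $\Delta=v_1-v_2=-\lambda^2Y$ and $\delta=|z_1-z_2|$, and let $z_>$, $z_<$ be the larger and the smaller of $z_1,z_2$. We write $\Ai_j=\Ai(z_j+s)$, $\Bi_<=\Bi(z_<+s)$, and so on. Expressing the resolvent of $-\diff_z^2+z$ through its propagator \cite{AH} gives the classical identity
\begin{equation}\label{stark}
\Ai(z_>)\Ci_+(z_<)=\frac{e^{i\pi/4}}{2\pi^{3/2}}\int_0^\infty \exp\Big(-i\Big[\frac{p^3}{12}+p\,\frac{z_1+z_2}2-\frac{\delta^2}{4p}\Big]\Big)\frac{dp}{\sqrt p}.
\end{equation}
At $p=\Delta$ the bracket equals $\vartheta_1-\vartheta_2+X^2/4Y$. Shifting $z_1,z_2$ by $s$ and using Fourier inversion in \eqref{stark} and in its complex conjugate, we get
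\[
\lambda e^{-i(\vartheta_1-\vartheta_2)}\int_\R e^{-is\Delta}\Ai_>(\Bi_<\pm i\Ai_<)\,ds=\pm2i\,\one_{\pm Y>0}K .
\]
With $x''=x+s/\lambda$ in \eqref{G.def}, it follows that
\begin{equation}\label{H.rep}
H=\frac\lambda2e^{-i(\vartheta_1-\vartheta_2)}\,\Gamma,\qquad \Gamma=\int_\R e^{-is\Delta}\,W_1R(s)W_2\,ds,
\end{equation}
where, with $D=\Ai_>\Bi_<-\Bi_>\Ai_<$,
\begin{align*}
R(s)&=\begin{pmatrix}\Ai_1\Ai_2&\Ai_>\Bi_<\\ \Ai_>\Bi_<&-\Ai_1\Ai_2\end{pmatrix},&& s>0,\\
R(s)&=\begin{pmatrix}0&\one_{z_1<z_2}D\\ \one_{z_1>z_2}D&-\Ai_1\Ai_2-\Bi_1\Bi_2\end{pmatrix},&& s<0.
\end{align*}

Split $\Gamma=\Gamma^o+\Gamma^e$ according to $s<-z_>$ and $s>-z_>$. Since $\omega$ is nondecreasing and convex, the product of all real exponential factors in each term of $W_1RW_2$ is at most one. So Lemma \ref{lem:exp} gives
\begin{equation}\label{Ge}
|\Gamma^e|\lesssim\min\big\{|\Delta|^{-1/2},\ \ip\delta^{1/4}|\Delta|^{-1},\ \ip\delta^{-1/4}+\delta^{-1}\big\}.
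\end{equation}
To describe $\Gamma^o$, let $c_\pm=\one_{(-\infty,0)}\Ci_\pm$. For signs $\alpha,\beta$ and an interval $I$ put
\begin{equation}\label{I.def}
\calI_{\alpha\beta}(I)=\int_Ie^{-is\Delta}c_\alpha(z_1+s)\overline{c_\beta(z_2+s)}\,ds .
\end{equation}
The phase of this integral has derivative $-(\Delta+\nu)$, where
\[
\nu=\alpha r_1-\beta r_2,\qquad r_j=|z_j+s|^{1/2}.
\]
The entries of $\Gamma^o$ are linear combinations of the $\calI_{\alpha\beta}(\R_\pm)$, each multiplied by one of the factors
\begin{equation}\label{factors}
1,\qquad e^{-\omega_1-\omega_2},\qquad \one_{z_1\gtrless z_2}\,e^{-|\omega_1-\omega_2|}.
\end{equation}
Terms with $\alpha\ne\beta$ occur only for $s>0$, because $\Ai_1\Ai_2+\Bi_1\Bi_2$ and $\pm D$ are the real and imaginary parts of $\Ci_+(z_1+s)\overline{\Ci_+(z_2+s)}$.

\subsection{Uniform Bounds}

\begin{proposition}\label{prop:H}
We have $|H|\lesssim|Y|^{-1/2}$ for all $t>0$ and $(x,y)$. For any $t_0>0$, the following hold uniformly in $t\ge t_0$ and $(x,y)\in\R^2$.
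\begin{enumerate}[\upshape(i)]
\item $H$ is admissible.
\item $|(v_1-v_2)H|\lesssim\lambda w_1w_2$.
\item The kernel $w_1Hw_2^{-1}$ satisfies \eqref{adm}.
\end{enumerate}
\end{proposition}

\begin{proof}
The pointwise bound follows from \eqref{Ge} and Lemma \ref{lem:osc}(c). We regard $\Gamma$ as a kernel in the variables $(z,v)$. Since $dz\,dv=\lambda^3d\bx'$,
\begin{equation}\label{scale}
\|H\|_{L^p\to L^q}=\tfrac12\lambda^{1-3(1/p'+1/q)}\|\Gamma\|_{L^p\to L^q},
\end{equation}
and the same holds for any part of $\Gamma$. Observe also that \eqref{adm} is preserved when a kernel is multiplied by a superposition, of finite total mass, of products $b_1(\bx_1)b_2(\bx_2)$ with $|b_j|\le1$. By Fourier inversion, $e^{-|\omega_1-\omega_2|}$ is such a superposition.

(i) By \eqref{Ge}, $|\Gamma^e|\lesssim1+(\delta+|\Delta|^{1/2})^{-1}$. The first term maps $L^1$ to $L^\infty$. The second is a convolution kernel in weak $L^3$, so it maps $L^{6/5}$ to $L^6$. For $\Gamma^o$, put
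\[
(\calC_\alpha g)(z,v)=\int e^{-isv}c_\alpha(z+s)g(s)\,ds,
\]
so that $\calI_{\alpha\beta}(I)$ is the kernel of $\calC_\alpha\one_I\calC_\beta^*$. For fixed $v$ the map $\calC_\alpha$ is bounded from $L^2_s$ to $L^2_z$ by Lemma \ref{lem:osc}(d), and Lemma \ref{lem:osc}(c) is the corresponding dispersive estimate. The usual $TT^*$ argument shows that $\calC_\alpha:L^2(\R)\to L^6(\R^2)$ is bounded. Hence $\calI_{\alpha\beta}(I)$ maps $L^{6/5}$ to $L^6$. This remains true after multiplication by $\one_{z_1\gtrless z_2}$, because triangular truncation preserves $L^p\to L^q$ bounds when $p<q$ \cite{CK}. Now use \eqref{scale}.

(ii) For $\Gamma^e$ use \eqref{Ge}. In $\Gamma^o$ we always have $|\nu|\le w_1^2+w_2^2$. Indeed $|r_1-r_2|\le\delta^{1/2}$, while $r_j\le w_j^2$ for $0<s<-z_>$. If $|\Delta|\ge2(w_1^2+w_2^2)$, then $|\Delta\Gamma^o|\lesssim1$ by Lemma \ref{lem:osc}(a). Otherwise $|\Delta\Gamma^o|\lesssim|\Delta|^{1/2}\lesssim w_1w_2$.

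(iii) Define $j=j(z)\ge0$ by $4^j\le\ip z<4^{j+1}$, and let $\one_j$ be the indicator of a level set. We may replace $w$ by $2^{j/2}$. The factor $2^{(j_1-j_2)/2}\one_{j_1\le j_2+3}$ is a summable function of $j_1-j_2$, hence a superposition as above. So by (i) we need only consider $j_1>j_2+3$. There $\delta\approx4^{j_1}$ and $\sgn(z_1-z_2)=\sgn z_1$, so the factors \eqref{factors} can be ignored.

By \eqref{Ge}, $\Gamma^e=O(\delta^{-1/4})$. On the part $s>-4^{j_1+2}$ of $\Gamma^o$ we have $|\nu|\ge\delta/(r_1+r_2)\gtrsim\delta^{1/2}$. So this part is also $O(\delta^{-1/4})$, by Lemma \ref{lem:osc}(a) if $|\Delta|\ll\delta^{1/2}$ and by Lemma \ref{lem:osc}(c) otherwise. After multiplication by the weights these kernels are bounded, so they map $L^1$ to $L^\infty$.

With $I_n=(-4^{n+1},-4^n]$, it remains to bound $\sum_{m\in\mathbb Z}T_m$, where
\[
T_m=\sum_{j_1,j_2}2^{(j_1-j_2)/2}\,\one_{j_1}\calC_\alpha\one_{I_n}\calC_\alpha^*\one_{j_2},\qquad n=j_1+j_2+m,
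\]
and the sum is over $j_1>j_2+3$, $n\ge j_1+2$. Here $r_1\approx r_2\approx2^n$ and $|\nu|\approx4^{j_1}2^{-n}$. By Lemma \ref{lem:osc}(b), $\|T_m\|_{L^1\to L^\infty}\lesssim2^{m/2}$.

Let $\hat f(z,s)=\int e^{isv}f(z,v)\,dv$. The Cauchy-Schwarz inequality in $z$ gives the local smoothing bound
\[
\|\one_{I_n}\calC_\alpha^*\one_{j_2}f\|_2^2\lesssim2^{2j_2-n}\|\one_{I_n}(s)\one_{j_2}(z)\hat f\|_2^2 .
\]
When one of $j_1,j_2$ is fixed, the intervals $I_n$ are disjoint as the other varies. Therefore
\[
\|T_mf\|_6^2\le\sum_{j_1}\|\one_{j_1}T_mf\|_6^2\lesssim\sum_{j_1,j_2}2^{j_1-j_2}\|\one_{I_n}\calC_\alpha^*\one_{j_2}f\|_2^2\lesssim2^{-m}\|f\|_2^2 .
\]
Put $\mu=\lambda2^{m/2}$. By \eqref{scale}, the corresponding part of the weighted kernel has norm $O(\mu)$ from $L^1$ to $L^\infty$ and $O(\mu^{-1})$ from $L^2$ to $L^6$. By interpolation it has norm $O(\mu^{-1/3})$ from $L^{3/2}$ to $L^9$. We sum the first bound over $\mu\le1$ and the last over $\mu>1$.
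\end{proof}

Weights do not affect invertibility, by the following standard argument.

\begin{lemma}\label{lem:weight}
Let $\rho>0$ a.e., and let $\calK$ be an operator that is compact on both $L^2$ and $L^2(\rho^2d\bx')$. If $S-\calK$ is invertible on the first space, it is invertible on the second, and the inverses agree on the intersection.
\end{lemma}

\begin{proof}
On the intersection, $\calK$ is compact and $S-\calK$ is injective, hence bijective. So $S-\calK$ has dense range in $L^2(\rho^2d\bx')$, where it is Fredholm of index zero.
\end{proof}

\section{The Reconstruction Formula}\label{sec:recon}

\begin{theorem}\label{thm:formula}
For all $t>0$ and $(x,y)$, the operator $M=S-VHV$ is invertible. If $u_0\in\bE\cap L^1$, the solution of \eqref{KP} is continuous for $t>0$ and is given by
\begin{equation}\label{formula}
u=\diff_xQ,\qquad Q=\ip{V\phi,M^{-1}V\phi}.
\end{equation}
\end{theorem}

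The proof occupies this section.

\subsection{Invertibility}
Let $\varphi_A^{x''}$ and $\varphi_B^{x''}$ be the components of $\varphi^{x''}$. With $\omega$ taken at the fixed point $x$, define maps from $L^2(\R^2)$ to $L^2(\R,dx'')$ by
\begin{gather*}
R_1h=\one_{x''>x}\ip{e^\omega\varphi_A^{x''},Vh},\qquad R_2h=\ip{e^{-\omega}\varphi_A^{x''},Vh},\\
R_3h=\one_{x''<x}\ip{e^{-\omega}\varphi_B^{x''},Vh}.
\end{gather*}
Since $K=\int\varphi_A^{x''}(\varphi_A^{x''})^*dx''$, the entries of $H$ satisfy
\begin{gather*}
2VH_{11}V=R_1^*R_1,\qquad -2VH_{22}V=R_2^*R_2+R_3^*R_3,\\
2e^{-2\omega}VH_{12}V=2i\,e^{-\omega}V\one_{Y>0}KVe^{-\omega}-iR_2^*R_2-R_2^*R_3 .
\end{gather*}
When $Vh$ is bounded with compact support, these hold as identities of forms by dominated convergence, since the truncated $x''$-integrals are $O(|Y|^{-1/2})$ by Appendix \ref{app:airy}. By density the $R_j$ are bounded and the identities hold in general.

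Thus $M$ has the form \eqref{block}, and $M-S$ is compact. Suppose $Mh=0$. Then $R_2h_2=R_3h_2=0$ and $\varsigma h_2=VH_{12}Vh_2$. Hence $e^{-\omega}h_2$ is in the kernel of $\varsigma-iV\one_{Y>0}KV$, so $h_2=0$.

Also $R_1h_1=0$ and $\varsigma h_1=VH_{21}Vh_1$. Mark with a hat the objects belonging to a point $\hat x>x$. Since $\hat G_{21}-G_{21}=-\frac12\int_x^{\hat x}\varphi_B^{x''}(\varphi_A^{x''})^*dx''$, the $L^2$ function $\hat h=e^{\omega-\hat\omega}h_1$ satisfies $\varsigma\hat h=V\hat H_{21}V\hat h$. We claim that $\hat H_{21}\to0$ a.e.\ as $\hat x\to\infty$. In \eqref{H.rep}, the part $\hat z_<+s<L$ carries the factor $e^{-|\hat\omega_1-\hat\omega_2|}$, which tends to zero if $z_1\ne z_2$. The rest is $O(L^{-1/2}|\Delta|^{-1})$ by Lemma \ref{lem:exp}, which proves the claim. By Lemma \ref{lem:adm}, $\|V\hat H_{21}V\|<1$ for large $\hat x$, so $h_1=0$. Hence $M$ is invertible.

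By Proposition \ref{prop:H}(iii) and Lemmas \ref{lem:adm}(i) and \ref{lem:weight}, the operator
\[
M_w=S-VwHw^{-1}V
\]
is also invertible. Truncating $V$ shows that $M$ and $M_w$ are norm continuous in $(t,x,y)$. We write $T=VM^{-1}V=VS(1-VHVS)^{-1}V$, so that $Q=\ip{\phi,T\phi}$. As maps from $L^\infty$ to $L^1$, both $T$ and $wTw^{-1}$ depend continuously on $u_0\in L^1\cap L^3$, locally uniformly in $(t,x,y)$.

\subsection{The Differential Equation}\label{subsec:dress}
In this subsection $u$ denotes $\diff_xQ$. Suppose first that $u_0\neq0$ is bounded with compact support. Put $M_0=S-VGV=W^{-1}MW^{-1}$ and $f=V\varphi/\sqrt2$, so that $Q=2\ip{f,M_0^{-1}f}$. For $Y\ne0$ the phases in \eqref{G.def} are nonstationary as $x''\to-\infty$, and each integration by parts gains a factor $|x''|^{-1}$. So the integral may be computed with a smooth cutoff and differentiated under the integral sign, with no contribution from $-\infty$. By \eqref{phi.eq},
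\begin{gather*}
\diff_xM_0=ff^*,\qquad \diff_yM_0=-i(f_xf^*-ff_x^*),\\
\diff_tM_0=-4(f_{xx}f^*-f_xf_x^*+ff_{xx}^*).
\end{gather*}

We now follow the dressing method. Let $\psi_k=M_0^{-1}\diff_x^kf$, $\psi=\psi_0$, and $s_{jk}=\ip{\diff_x^jf,\psi_k}$. Then
\begin{align*}
\psi_{k+1}&=\diff_x\psi_k+s_{0k}\psi, & \diff_xs_{jk}&=s_{j+1,k}+s_{j,k+1}-s_{j0}s_{0k},\\
i\psi_y&=\psi_2-s_{00}\psi_1+s_{10}\psi, & -\tfrac14\psi_t&=\psi_3-s_{00}\psi_2+s_{10}\psi_1-s_{20}\psi,
\end{align*}
and $i\diff_ys_{00}=\diff_x(s_{01}-s_{10})$. Eliminating $\psi_1,\psi_2,\psi_3$ gives
\begin{equation}\label{Lax}
-i\psi_y+\psi_{xx}+u\psi=0,\qquad \psi_t+4\psi_{xxx}+6u\psi_x+3(u_x+iQ_y)\psi=0 .
\end{equation}
The commutator of these two operators is a multiplication operator, and $\psi$ never vanishes. Hence
\begin{equation}\label{KP.Q}
u_t+6uu_x+u_{xxx}=3Q_{yy}\qquad(t>0).
\end{equation}

Next, $W\varphi_x=\phi'-i\lambda v\phi$ and $[v,T]=T[v,H]T$. Therefore
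\begin{equation}\label{u.three}
\diff_xQ=2\real\ip{\phi',T\phi}+i\lambda\ip{T\phi,[v,H]T\phi}-\tfrac12\ip{\phi,T\phi}^2 .
\end{equation}
We have $\|wT\phi\|_1\lesssim\lambda\|M_w^{-1}\|\|u_0\|_1$. With Proposition \ref{prop:H}(ii), this shows that the right side of \eqref{u.three} is continuous in $u_0\in L^1\cap L^3$, locally uniformly in $(t,x,y)$. So for all such $u_0$, \eqref{u.three} holds and $\diff_xQ$ is continuous. Likewise, the first equation in \eqref{Lax} holds in the sense of distributions for $\ip{g,WM^{-1}V\phi}$, whenever $g$ is bounded with compact support.

\subsection{The Initial Condition}
For the data $\eps u_0$ with $\eps$ small, $Q=\sum_{n\ge1}\eps^nQ_n$, where
\[
Q_n=\ip{\phi,U(HU)^{n-1}\phi},\qquad U=V^2S.
\]
Let $\Lambda=-\diff_x^3+3\diff_x^{-1}\diff_y^2$. For $u_0\in H^\infty$ define the Picard terms in $C([0,\infty);H^\infty)$ by
\[
u_1=e^{t\Lambda}u_0,\qquad u_n=-3\sum_{j=1}^{n-1}\int_0^te^{(t-t')\Lambda}\diff_x(u_ju_{n-j})\,dt' .
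\]

\begin{proposition}\label{prop:picard}
If $u_0\in C_c^\infty$, then $\diff_xQ_n=u_n$ for all $n\geq1$ and $t>0$.
\end{proposition}

\begin{proof}
Evaluating the Gaussian integral in the transverse frequency, we find that the kernel of $e^{t\Lambda}$ is $\lambda^3\pi^{-3/2}\int_0^\infty\sqrt p\cos(p^3/12+pz+\pi/4)\,dp$. By \eqref{stark} with $z_1=z_2$,
\begin{equation}\label{linear}
e^{t\Lambda}u_0=\frac1{6t}\int(\Ai\Bi)'(z)\,u_0(\bx')\,d\bx'=\diff_xQ_1 .
\end{equation}

Let $n\ge2$. We show that $Q_n$ is bounded and tends to zero pointwise as $t\downarrow0$. Since $|\phi|\lesssim|12t(x-x')-(y-y')^2|^{-1/4}$, the function $\phi$ is bounded in $L^{3/2}(\operatorname{supp}u_0)$, uniformly in $(t,x,y)$. On this set $H$ is uniformly bounded from $L^{3/2}$ to $L^3$. So $Q_n$ is bounded.

Fix $(x,y)$ and let $t\downarrow0$. If $y'\ne y$, then $|v|\approx\lambda^2$, $z\to-\infty$, and eventually $W$ is the identity. Call the pair $(\bx',\alpha)$ \emph{slow} if $\alpha v<0$ and \emph{fast} otherwise. The function $\lambda e^{-i\vartheta}\Ci_\alpha(z)$ is bounded, with frequency $\lambda(v+\alpha|z|^{1/2})$ in $x'$. For a fast pair the frequency tends to infinity. For a slow pair it tends to $(x-x')/2(y-y')$, and the function converges locally uniformly in $x$. Let $\calN$ be the space of functions that are proportional to $n_+$ for $y'>y$ and to $n_-$ for $y'<y$, and let $\Pi$ be the pointwise orthogonal projection onto $\calN$. Then every weak limit $\phi_0$ of $\phi$ lies in $\calN$.

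The integral in \eqref{G.def} equals $\frac\lambda4e^{-i(\vartheta_1-\vartheta_2)}\sum n_\alpha n_\beta^*\,\calI_{\alpha\beta}(\R_-)$. Take $y_1,y_2,y$ distinct. The function $\Delta+\nu$ is monotone in $s$. As $s\to-\infty$ it tends to $\Delta$ if $\alpha=\beta$, and to $\alpha\infty$ if $\alpha\neq\beta$. At $s=0$ it equals $(v_1+\alpha|v_1|)-(v_2+\beta|v_2|)+o(1)$.

If one of $(\bx_1,\alpha)$ and $(\bx_2,\beta)$ is fast, these two end values have the same sign and size $\gtrsim\lambda^2$. Then $\lambda\calI_{\alpha\beta}(\R_-)\to0$ by Lemma \ref{lem:osc}(a). If both are slow, the integrand converges locally uniformly in $x''$, and $\lambda(\Delta+\nu)$ tends to a nonconstant affine function of $x''$. By monotonicity and Lemma \ref{lem:osc}(a), the tail $x''<-L$ is $O(L^{-1})$ for small $t$, so the integral converges. Hence $H\to H_*=H^0+\Pi B\Pi$ a.e., for some kernel $B$.

By Lemma \ref{lem:adm}(i), $Q_n\to\ip{\phi_0,U(H_*U)^{n-1}\phi_0}$ along any sequence on which $\phi\rightharpoonup\phi_0$. Now $n_\pm^*Un_\pm=0$, so $\Pi U\Pi=0$. Also
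\[
H^0=-\tfrac12K\big(\one_{Y>0}\,n_+n_-^*+\one_{Y<0}\,n_-n_+^*\big),
\]
so $H^0U$ maps $\calN$ into $\calN$. The same is then true of $H_*U$, and the limit is zero.

Suppose that $\diff_xQ_j=u_j$ for $j<n$. By \eqref{KP.Q}, $d=\diff_xQ_n-u_n$ solves $(d_t+d_{xxx})_x=3d_{yy}$, and $d(t)\to0$ in $\mathcal S'$ as $t\downarrow0$. Pair $d$ with linear solutions whose Fourier transforms are smooth and compactly supported away from $p=0$, where $p$ is dual to $x$. The pairing is constant in time, so $\hat d(t)$ is supported in $\{p=0\}$. But $d(t)\in\diff_xL^\infty+L^2$, so its smooth localization to $|p|<h$ tends to zero in $\mathcal S'$ as $h\to0$. Thus $d=0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:formula}]
Let $u_0\in\bE\cap L^1$ have compactly supported Fourier transform. Cutting off in space and passing to the limit, we see that Proposition \ref{prop:picard} holds for $u_0$. Consider both sides of \eqref{formula} for the data $\eps u_0$, paired with a test function. The right side is real analytic in $\eps\in\R$, because $1-\eps VHVS$ is invertible for every real $\eps$. The left side is real analytic by Lemma \ref{lem:an}. Their Taylor series at $\eps=0$ agree, so they agree at $\eps=1$. Such data are dense in $\bE\cap L^1$, and both sides of \eqref{formula} depend continuously on $u_0$ as distributions.
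\end{proof}

\section{Large-Time Asymptotics}\label{sec:asy}

We argue along sequences of points $(t,x,y)$ with $t\to\infty$, and we pass to subsequences freely. We write $z_0,\vartheta_0,w_0,W_0$ for the values at $\bx'=0$. Thus $z_0=(12t)^{2/3}a$ and
\begin{equation}\label{z.exp}
z=z_0-\lambda(x'-2k_0y')-\lambda^4y'^2 .
\end{equation}

\subsection{Limits of the Green's Function}

\begin{proposition}\label{prop:lim}
Along a subsequence, $H$ converges a.e.\ to a kernel $H_\infty$. If $(k_0,a)$ has a finite limit, denoted by the same letters, then:
\begin{enumerate}[\upshape(i)]
\item For $a<0$, $H_\infty=H_{k_-,k_+}$.
\item For $a\ge0$, with $k=k_+$, $\chi=e_k/|e_k|$ and $\gamma=\lim e^{-2\omega(z_0)}$,
\begin{equation}\label{M.tri}
S-VH_\infty V=\begin{pmatrix}0&\chi N(k)^*\overline\chi\\ \chi N(k)\overline\chi&\gamma VKV\end{pmatrix}.
\end{equation}
\end{enumerate}
If $|k_0|+|a|\to\infty$, then $S-VH_\infty V$ is invertible. If $k_0$ is bounded and $a\to+\infty$, then $H_\infty=0$.
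\end{proposition}

\begin{proof}
Fix $\bx_1,\bx_2$ with $Y\ne0$, so that $\Delta\to0$. Put
\begin{gather*}
\tilde k=\tfrac\lambda2(v_1+v_2)=k_0+o(1),\qquad \tilde a=\tfrac{\lambda^2}2(z_1+z_2)=\lambda^3x-\tilde k^2+o(1),\\
\xi=X-2\tilde kY=(z_2-z_1)/\lambda,\qquad c=\tilde a+\lambda^2s .
\end{gather*}
The arguments $z_1+s$ and $z_2+s$ become $\lambda^{-2}c\mp\lambda\xi/2$, and
\begin{equation}\label{c.var}
\lambda e^{-i(\vartheta_1-\vartheta_2)}e^{-is\Delta}\,ds=e^{-i\Delta^3/12}\,e_{\tilde k}(X,Y)\,e^{icY}\lambda^{-1}dc .
\end{equation}
Terms $\calI_{\alpha\beta}$ with $\alpha\ne\beta$ contribute $O(\lambda)$ to $H$. Indeed $|\nu|\ge2$ outside an interval of length one, so Lemma \ref{lem:osc}(a) applies. We discard these terms.

\medskip
\emph{Case 1: $k_0$ converges.} Then $\tilde a=a+o(1)$, and we may assume that $a$ converges in $[-\infty,\infty]$. The integrands are $O(|c^2-\lambda^6\xi^2/4|^{-1/4})$, hence locally uniformly integrable in $c$. The tails $|c|>L$ contribute $O(L^{-1/2})$, by Lemma \ref{lem:exp} and by Lemma \ref{lem:osc}(a), since $|\nu|\le|\Delta|/2$ for $c<-L$ and $L$ large. So we may pass to the limit under the integral sign. The Airy asymptotics give
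\begin{align*}
\lambda^{-1}\Ci_\pm(z_1+s)\overline{\Ci_\pm(z_2+s)}&\to\frac{e^{\pm i\sqrt{-c}\,\xi}}{\pi\sqrt{-c}},&&c<0,\\
\lambda^{-1}\Ai_1\Bi_2&\to\frac{e^{\sqrt c\,\xi}}{2\pi\sqrt c},&&c>0,
\end{align*}
and the diagonal entries of $\lambda^{-1}W_1RW_2$ tend to zero for $c>0$, $c\ne a$.

If $-\infty\le a<0$, the weights are trivial. The substitution $k=k_0\pm\sqrt{-c}$ shows that the integral in \eqref{G.def} tends to $n_-n_-^*K_{(-\infty,k_-)}+n_+n_+^*K_{(k_+,\infty)}$. This gives (i), and it gives $H_\infty=H_{-\infty,\infty}$ when $a=-\infty$.

If $0\le a<\infty$, then $\omega_2-\omega_1\to\sqrt a\,\xi$. We get $H_{11}\to0$, $H_{22}\to-\gamma K$, and
\[
H_{21}\to e_{k_0}(X,Y)\,e^{\sqrt a\,\xi}\int_\R e^{icY}\,\frac{e^{-\sqrt c|\xi|}-\one_{c<a}e^{-\sqrt c\,\xi}}{4\pi\sqrt c}\,dc .
\]
The limit is $\chi(X,Y)g_k$. To see this, note that $\chi(X,Y)=e_{k_0}(X,Y)e^{iaY}$ and that, for $a>0$,
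\[
g_k=\frac1{4\pi^2}\iint\frac{e^{ip\xi+i(c-a)Y}}{(p+i\sqrt a)^2+c}\,dp\,dc ,
\]
and compute the $p$-integral by residues. The case $a=0$ follows by continuity. This proves (ii). If $a=+\infty$, the integrands tend to zero for $\xi\neq0$, so $H_\infty=0$.

\medskip
\emph{Case 2: $k_0\to+\infty$.} (The case $k_0\to-\infty$ is symmetric.) We may assume that $x/2y\to\ell\in[-\infty,\infty]$. Now $|\xi|\to\infty$, so $\lambda\Gamma^e=O(\lambda+|\xi|^{-1})\to0$ by \eqref{Ge}. In $\calI_{\alpha\alpha}$, the part $-z_>-s<\delta+1$ is $O(1)$. This is trivial for $\delta\le1$, and for $\delta>1$ it follows from $|\nu|\gtrsim1$.

On the remaining part we use the monotone variable $k=\tilde k+\alpha\lambda(r_1+r_2)/2$, for which
\begin{gather*}
\nu=\frac{\lambda^2\xi}{2(k-\tilde k)},\qquad \frac{\lambda}{\Delta+\nu}=\frac{\alpha(r_1+r_2)}{X-2kY},\\
c=-(k-\tilde k)^2-\frac{\lambda^2\nu^2}4,\qquad \frac{2\alpha}3(r_1^3-r_2^3)=\xi(k-\tilde k)+\frac{\nu^3}6 .
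\end{gather*}
Here $r_1\approx r_2$, so by \eqref{Ci.asy} the product of $r_1+r_2$ with the amplitude of $\calI_{\alpha\alpha}$ is uniformly bounded and of uniformly bounded variation. Integration by parts shows that $|k|>L$ contributes $O(L^{-1})$ to $H$. For $|k|\le L$ only $\alpha=-$ occurs, $\nu\to0$, and \eqref{c.var} times $\Ci_-(z_1+s)\overline{\Ci_-(z_2+s)}$ tends to $\frac2\pi e_k(X,Y)\,|dk|$. The condition $s<0$ reads $2k\tilde k-k^2<\lambda^3x+o(1)$, which becomes $k<\ell$ in the limit.

If $\ell<\infty$, then $a=k_0(x/y-k_0)$ and \eqref{z.exp} show that $z_j\to-\infty$. The weights are trivial, and \eqref{G.def} gives $H_\infty=H_{\ell,\infty}$.

If $\ell=\infty$, the part $s>0$ of \eqref{H.rep} tends to zero. The factors \eqref{factors} are bounded and have a bounded number of intervals of monotonicity in each variable. So they are precompact in $L^1_{\mathrm{loc}}$, and $H$ converges a.e.\ along a subsequence. Eventually $z_1-z_2$ has the sign of $Y$. By the form of $R(s)$ for $s<0$, the $11$ entry of $H_\infty$ vanishes and the $21$ entry is supported in $\{Y>0\}$.

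In all cases with $|k_0|+|a|\to\infty$, invertibility now follows from Lemma \ref{lem:Mkl} or Lemma \ref{lem:adm}(iii).
\end{proof}

\subsection{Regular Velocities}

\begin{theorem}\label{thm:reg}
Let $u_0\in\bE\cap L^1$ and consider a sequence with $t\to\infty$.
\begin{enumerate}[\upshape(a)]
\item Suppose $(\zeta,\eta)$ converges to a point outside $\calE$. If $a\le0$ at that point, then $6tu-\real[AF(z_0)]\to0$, where $A=A(k_-,k_+)$ is taken at the limit. If $a>0$ there, then $tu\to0$.
\item If $(\zeta,\eta)\to\infty$, then $tu\to0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{prop:lim} and Lemmas \ref{lem:adm} and \ref{lem:Mkl}, $M$ converges in norm to an invertible operator $M_\infty=S-VH_\infty V$. Let $\tilde w=w/(1+|z_0|+\lambda|k_0|)^{1/4}$. By \eqref{z.exp} we may assume that $\tilde w$ converges locally uniformly to a function $\rho=(c_0^2+(c_1+c_2y')^2)^{1/8}\not\equiv0$. Also $\tilde w^{-1}$ is bounded in $L^p_{\mathrm{loc}}$ for $p<4$, so $\tilde w^{-1}\to\rho^{-1}$ in $L^3_{\mathrm{loc}}$. By Proposition \ref{prop:H}(iii) we may truncate $V$, and then Lemma \ref{lem:adm}(i) with $(p,q)=(6/5,2)$ shows that $M_w\to\rho M_\infty\rho^{-1}$ in norm. By Lemma \ref{lem:weight} the limit is invertible. Hence $M_w^{-1}\to S+\calK$ in norm, with $\calK$ compact.

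The last two terms in \eqref{u.three} are therefore $O(\lambda^4)$, and
\begin{equation}\label{u.lead}
12t\,u=2\real\ip{f',M_w^{-1}f}+O(t^{-1/3}),\qquad f=\frac{Vw\phi}{\lambda},\quad f'=\frac{V\phi'}{\lambda^2w}.
\end{equation}
Here $|f|+|f'|\lesssim V$. In case (a), $\rho$ is constant and $e^{-i(\vartheta-\vartheta_0)}\to e_{k_0}e^{iay'}$.

\medskip
\emph{The case $a<0$.} Let $f_\pm=Vn_\pm e_{k_\pm}$. By \eqref{z.exp} and dominated convergence, up to $o(1)$ in $L^2$,
\[
f=\tfrac12e^{-i\vartheta_0}w_0\sum_\pm\Ci_\pm(z_0)f_\pm,\qquad f'=\tfrac12e^{-i\vartheta_0}w_0^{-1}\sum_\pm\Ci_\pm'(z_0)f_\pm .
\]
Since $M_\infty$ is self-adjoint,
\[
12tu=\frac14\sum_{\alpha,\beta}\ip{f_\alpha,M_\infty^{-1}f_\beta}\big(\overline{\Ci_\alpha}\Ci_\beta\big)'(z_0)+o(1).
\]
As $z_0\to-\infty$ we have $(|\Ci_\pm|^2)'\to0$ and $(\Ci_+^2)'=2iF+o(1)$. By \eqref{AF.def} the right side is $2\real[AF(z_0)]+o(1)$.

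\medskip
\emph{The case $a\ge0$.} Now, up to $o(1)$,
\[
f=e^{-i\vartheta_0}V\chi\,w_0W_0\Phi(z_0),\qquad f'=e^{-i\vartheta_0}V\chi\,w_0^{-1}W_0\Phi'(z_0).
\]
Put $\tau=\ip{V,N(k)^{-1}V}$, $h=\chi N(k)^{*-1}V$ and $\beta=\ip{h,VKVh}$. Inverting \eqref{M.tri}, we find that the $2\times2$ matrix $\ip{V\chi,M_\infty^{-1}V\chi}$ is $\left(\begin{smallmatrix}-\gamma\beta&\tau\\ \overline\tau&0\end{smallmatrix}\right)$. The function $e^{2\omega}(\Ai^2)'$ is bounded, so $\gamma e^{2\omega(z_0)}(\Ai^2)'(z_0)=(\Ai^2)'(z_0)+o(1)$. Thus
\[
12tu=2\real\tau\,(\Ai\Bi)'(z_0)-\beta\,(\Ai^2)'(z_0)+o(1).
\]
If $a>0$, then $z_0\to+\infty$ and this tends to zero. If $a=0$, then \eqref{M.tri} with $\gamma=1$ is $M_{k,k}$. So \eqref{AF.def} gives $A=\real\tau+i\beta/2$, which proves (a). In terms of the scattering solutions, for which $u_0\mu^+=VN(k)^{-1}V$ and $u_0\mu^-=VN(k)^{*-1}V$, this says
\begin{equation}\label{A.diag}
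A(k,k)=\real\int u_0\mu^+\,d\bx'+\frac i{4\pi}\int_\R\Big|\int u_0\mu^-e_k\overline{e_l}\,d\bx'\Big|^2dl .
\end{equation}

\medskip
\emph{Proof of} (b). By \eqref{linear} and \eqref{u.lead},
\[
12tu=12t\,e^{t\Lambda}u_0+2\real\ip{f',\calK f}+o(1).
\]
Since $\widehat{u_0}$ is continuous and $\diff_x^{-1}\diff_yu_0\in L^2$, we have $\int u_0\,dx=0$ for a.e.\ $y$. So $u_0$ is an $L^1$ limit of functions whose Fourier transforms are smooth and compactly supported in $\{p\ne0\}$. For such functions the linear solution is $O(t^{-2})$ outside a compact set of velocities, by nonstationary phase. As $(\Ai\Bi)'$ is bounded, \eqref{linear} gives $t\,e^{t\Lambda}u_0\to0$ along our sequence.

It remains to show that $\real\ip{f',\calK f}\to0$. If $k_0$ is bounded and $a\to+\infty$, then $\calK=0$. Otherwise fix $y'$, let $z^0=z(0,y')$, and regard $w\phi/\lambda$ as a function of $x'$. Along a subsequence on which $z^0$ is bounded below, we must have $|k_0|\to\infty$, and the function is, up to $o(1)$, a plane wave of frequency $\lambda v=k_0+o(1)$. If $z^0\to-\infty$, it is, up to $o(1)$, a sum of two plane waves with frequencies $\lambda(v\pm|z^0|^{1/2})$. These frequencies have sum $2k_0+o(1)$ and product $\lambda^3x$. Both diverge unless $|k_0|\to\infty$ and the limit $\ell$ of $x/2y$ is finite. Outside that case, therefore, $f\rightharpoonup0$ and $\calK f\to0$.

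In the remaining case $a\sim-k_0^2$, so $\rho$ is constant and $\calK$ is self-adjoint. Only one frequency stays bounded, say the one with sign $\alpha$. Since $\Ci_\alpha'\sim-i\alpha|z|^{1/2}\Ci_\alpha$, we have $f'+i\alpha f\rightharpoonup0$. Hence $\real\ip{f',\calK f}=\real\ip{-i\alpha f,\calK f}+o(1)=o(1)$.
\end{proof}

\subsection{Exceptional Velocities}

\begin{theorem}\label{thm:exc}
Let $u_0\in\bE\cap L^1$ and $k_*\in\calZ$. For every neighborhood $\Omega$ of $(12|k_*|^2,12\real k_*)$ we have $t\sup_\Omega|u|\to\infty$ as $t\to\infty$.
\end{theorem}

\begin{proof}
\emph{Real $k_*$.} For real $k\le l$ let $f_-=Vn_-e_k$ and $f_+=Vn_+e_l$. By \eqref{Hkl},
\[
\diff_kM_{k,l}=\frac1{4\pi}f_-f_-^*,\qquad \diff_lM_{k,l}=-\frac1{4\pi}f_+f_+^* .
\]
So the Fredholm determinant $d(k,l)=|\det(M_{k,l}M_{0,1}^{-1})|$ is defined and continuous. By Lemma \ref{lem:Mkl} it is positive for $k<l$ and vanishes at $(k_*,k_*)$. Differentiating twice gives $\diff_k\diff_l\log d=|A(k,l)|^2/4\pi^2$. For $k'<k<k_*<l<l'$ we obtain
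\[
\frac1{4\pi^2}\int_{k'}^{k}\int_l^{l'}|A|^2=\log\frac{d(k,l')\,d(k',l)}{d(k,l)\,d(k',l')} .
\]
The right side tends to infinity as $k,l\to k_*$. So $A$ is unbounded on $\Omega\cap\{a<0\}$. Near any point of this set \eqref{MST.form} holds uniformly by Theorem \ref{thm:reg}(a), and $e^{16itr^3}$ takes every value on the unit circle when $t$ is large. The claim follows.

\medskip
\emph{Nonreal $k_*$.} Suppose that $t|u|\le C_0$ on $\Omega$ along a sequence $t\to\infty$. Let $B\subset\Omega\cap\{a>0\}$ be a disc of small radius $\eps$ about the given velocity, whose closure contains no other point of $\calE$. Let $g$ be bounded with compact support, and define $f^\pm(\zeta,\eta)$ by
\[
\binom{e^{t\Theta^+}f^+}{e^{t\Theta^-}f^-}=\lambda^{-3/2}\int\overline g\,WM^{-1}V\phi\,d\bx',\qquad t\Theta^\pm=-i\vartheta_0\pm\omega(z_0).
\]
The functions $\Theta^\pm$ depend only on $(\zeta,\eta)$, with $\Theta^\pm_\zeta=-ik_\pm$ and $\Theta_\eta^\pm=ik_\pm^2$. By Proposition \ref{prop:lim}(ii), locally uniformly away from the center of $\overline B$ and with $k=k_+$,
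\begin{equation}\label{f.lim}
f^+\to\frac{\ip{g,e_kN(k)^{-1}V}}{\sqrt\pi\,a^{1/4}},\qquad f^-\to\frac{\ip{g,e_{\overline k}N(k)^{*-1}V}}{2\sqrt\pi\,a^{1/4}} .
\end{equation}
By the end of \S\ref{subsec:dress}, $f=f^\pm$ satisfies
\[
-if_\eta-2ik_\pm f_\zeta+t^{-1}f_{\zeta\zeta}+(tu+\Theta^\pm_{\zeta\zeta})f=0 .
\]

Let $\kappa\notin\R$ be the value of $k_\pm$ at the center of $B$. Let $h$ be the product of $f$ with a cutoff that is supported in $B$ and equals one near the center. By \eqref{f.lim}, $f$ is bounded where the cutoff is not constant. Hence
\[
(-i\diff_\eta-2i\kappa\diff_\zeta+t^{-1}\diff_\zeta^2)h=h_1+\diff_\zeta h_2,
\]
where $\|h_1\|_2\le C(1+C_0)\|h\|_2+C_{\eps,g}$ and $\|h_2\|_2\le C\eps\|h\|_2+C_{\eps,g}$. The symbol of the operator on the left has modulus at least $2|p\imag\kappa|$, where $p$ is dual to $\zeta$. Since $h$ is supported in $B$, at least half of $\|\hat h\|_2^2$ comes from $|p|>1/(4\eps)$. So $\|h\|_2\lesssim\eps\|h_1\|_2+\|h_2\|_2$. If $\eps$ is small enough, it follows that $\|h\|_2$ is bounded along the sequence.

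By Fatou's lemma the limits in \eqref{f.lim} are square integrable near $k_*$. A meromorphic function with this property has no pole. As $g$ is arbitrary, $N(k)^{-1}V$ and $N(k)^{*-1}V$ are bounded near $k_*$.

Finally, \eqref{Kg.def} gives $\diff_kg_k+i(X-2kY)g_k=i/2\pi$. Therefore, for $k\notin\calZ$,
\[
\diff_kN^{-1}+i\big[x'-2ky',N^{-1}\big]=\frac i{2\pi}\,(N^{-1}V)(N^{*-1}V)^*
\]
as forms on compactly supported functions. This is immediate when $u_0$ has compact support, and it follows in general by truncation. Since $k_*\in\calZ$, $N^{-1}$ has a pole of some order $m\ge1$ at $k_*$. The left side then has a pole of order $m+1$, while the right side is bounded. This is a contradiction.
\end{proof}

\appendix

\section{Airy-Type Integrals}\label{app:airy}

We use the standard asymptotics \cite[\S9.7]{DLMF}. For $z\ge0$, $\Ai=be^{-\omega}$ and $\Bi=be^{\omega}$, and for $z\le0$, $\Ci_\pm=be^{\pm\frac{2i}3|z|^{3/2}}$. In each case the amplitude satisfies $|b|+\ip z|b'|\lesssim\ip z^{-1/4}$. In the last case, as $z\to-\infty$,
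\begin{equation}\label{Ci.asy}
b=\pi^{-1/2}e^{\pm i\pi/4}|z|^{-1/4}\big(1+O(|z|^{-3/2})\big),
\end{equation}
and the expansion may be differentiated. Put $m(\sigma)=\ip\sigma^{-1/4}\ip{\sigma+\delta}^{-1/4}$.

\begin{lemma}\label{lem:osc}
Let $\sigma=-z_>-s$, let $I$ be an interval on which $\sigma>0$, and let $\calI=\calI_{\alpha\beta}(I)$ be given by \eqref{I.def}.
\begin{enumerate}[\upshape(a)]
\item $|\calI|\lesssim\sup_Im(\sigma)/\inf_I|\Delta+\nu|$.
\item If $\sigma$ varies by a bounded factor on $I$, then $|\calI|\lesssim\sup_I|\nu|^{-1/2}$.
\item $|\calI|\lesssim|\Delta|^{-1/2}$.
\item The functions $c_\pm$ have bounded Fourier transforms.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu(\sigma)=\sigma^{-1/4}(\sigma+\delta)^{-1/4}\ge m(\sigma)$. Then $d\nu/ds=\frac12\alpha\beta\mu^2\nu$, so $\nu$ is monotone. Parts (a) and (b) are van der Corput's first and second derivative tests.

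For (c), split $I$ into dyadic blocks $L\le\sigma\le2L$ with $L\in2^{\mathbb Z}$. On a full block, $\log|\nu|$ changes by an amount comparable to $L\mu(L)^2\le1$. The block on which $|\nu|=|\Delta|$, if there is one, and its neighbors contribute $O(|\Delta|^{-1/2})$ by (b). On every other block $|\Delta+\nu|\gtrsim|\Delta|L\mu(L)^2$, and this also holds if $\nu\equiv0$. By the trivial bound and (a), such a block contributes
\[
\lesssim\min\big\{L\mu(L),\ (|\Delta|L\mu(L))^{-1}\big\}.
\]
Since $L\mu(L)$ grows geometrically, the sum is $O(|\Delta|^{-1/2})$.

For (d), use dyadic blocks $|z|\approx L\ge1$ in the same way. At most three of them contain or adjoin the stationary point, and each of these contributes $O(1)$. The others contribute $O(L^{-3/4})$.
\end{proof}

\begin{lemma}\label{lem:exp}
Let $f_1,f_2\in\{\Ai,\Bi\}$, and let $E(s)=e^{\pm\omega(z_1+s)\pm\omega(z_2+s)}$, with a minus sign for $\Ai$ and a plus sign for $\Bi$. Let $I\subset(-z_>,\infty)$ be an interval with $E_I=\sup_IE<\infty$, and put
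\[
\calI=E_I^{-1}\int_Ie^{-is\Delta}f_1(z_1+s)f_2(z_2+s)\,ds .
\]
Then $|\calI|$ is bounded by a constant times the right side of \eqref{Ge}. If $z_<+s\ge L>0$ on $I$, then $|\calI|\lesssim\ip L^{-1/2}|\Delta|^{-1}$.
\end{lemma}

\begin{proof}
The function $E$ is monotone, and $|E'|\ge\kappa E$ with $\kappa=\omega'(z_>+s)-\omega'(z_<+s)$. So $\int_I\kappa E\le E_I$.

Consider first the part $z_<+s<0$. There $\kappa=(z_>+s)^{1/2}$, so $\int E\le2E_I$. The product $f_1f_2$ is $O(\ip\delta^{-1/4}E)$ and its derivative is $O(\ip\delta^{1/4}E)$. So this part of $\calI$ is $O(\ip\delta^{-1/4})$, and it is $O(\ip\delta^{1/4}|\Delta|^{-1})$ after an integration by parts. The geometric mean of these bounds is $|\Delta|^{-1/2}$.

On the part $\sigma=z_<+s>0$, we have $f_1f_2=bE$ with $|b|+\ip\sigma|b'|\lesssim m(\sigma)$. Integration by parts bounds the contribution of $\sigma\ge L$ by $\ip L^{-1/2}|\Delta|^{-1}$, for any $L\ge0$. The contribution of $\sigma\le L$ is trivially $O(L^{1/2})$, and the choice $L=|\Delta|^{-1}$ gives $|\Delta|^{-1/2}$. Finally, $\kappa\approx\delta(\sigma+\delta)^{-1/2}$. So $m/\kappa\lesssim\delta^{-1}$ for $\sigma\ge\delta$, and $m/\kappa\lesssim\delta^{-3/4}$ for $\sigma\le\delta$. If $\delta\le1$, the range $\sigma\le\delta$ trivially contributes $O(1)$. This gives the third bound.
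\end{proof}

\section{Analytic Dependence on the Size of the Data}\label{app:an}

The following lemma applies the Gevrey energy estimate of Levermore and Oliver \cite{LO}, with the size of the data as an additional variable.

\begin{lemma}\label{lem:an}
Let $u_0\in\bE$ have compactly supported Fourier transform, and let $u^\eps$ be the solution with data $\eps u_0$. For each $t>0$, the map $\eps\mapsto u^\eps(t)\in L^2$ is real analytic on $\R$. Its Taylor coefficients at $0$ are the Picard terms $u_n(t)$.
\end{lemma}

\begin{proof}
Fix a time interval $[0,T]$. By \cite{IKT}, all $x$-derivatives of $u=u^\eps$ and of $u_y$ are bounded in $L^2$, so all $x$-derivatives of $u$ are bounded in $L^\infty$. The classical energy method (see \cite{IN}) shows that $u$ remains in $H^\infty$ as long as $\nabla u$ is bounded. Let $B_2=\|\ip{\diff_x}u_{yy}\|_2$. The equation for $u_{yy}$ has the source $-6\diff_x(u_y^2)$, so $B_2'\lesssim B_2+\|u_y\|_\infty$. Also $\|u_y\|_\infty\lesssim1+B_2$. By Gronwall's inequality, $u\in C([0,T];H^\infty)$.

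The derivatives in $\eps$ solve linearized equations, and the same energy method shows that $u^\eps$ is smooth in $\eps$ with values in this space. Differentiating Duhamel's formula identifies the Taylor coefficients at $0$.

For $L>0$, the function $\mathcal U(t,x,y,\theta)=u^{L\cos\theta}(t,x,y)$ solves \eqref{KP} and is bounded in every $H^m(\R^2\times\mathbb T)$. Let $\xi$ be dual to $(x,y,\theta)$. For $R>0$ and $\sigma=\sigma(t)\in(0,1]$, put
\[
\mu=\min(|\xi|,R),\quad P=\ip\xi^4e^{\sigma\mu},\quad Z=\|P\widehat{\mathcal U}\|_2,\quad Z_1=\|\mu^{1/2}P\widehat{\mathcal U}\|_2 .
\]
Let $\xi=\xi_1+\xi_2$. The function $\mu$ is subadditive, and $e^{\sigma\mu}\le1+\sigma\mu e^{\sigma\mu}$. If $\mu(\xi)\ne\mu(\xi_1)$, then $|\xi_1|\le(\mu(\xi)\mu(\xi_1))^{1/2}+|\xi_2|$. Hence
\begin{align*}
|\xi_1|\,|P(\xi)-P(\xi_1)|&\lesssim\sum_{i\ne j}P(\xi_i)\big(\ip{\xi_j}+\sigma\ip{\xi_j}^2e^{\sigma\mu(\xi_j)}\big)\\
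&\qquad+\sigma\big(\mu(\xi)\mu(\xi_1)\big)^{1/2}P(\xi_1)\ip{\xi_2}e^{\sigma\mu(\xi_2)} .
\end{align*}
The multiplier $\Lambda$ is skew-adjoint and commutes with $P$. Commuting $P$ with $\mathcal U\diff_x$ and using Young's inequality, we get
\[
\tfrac12(Z^2)'\le(\sigma'+C\sigma Z)Z_1^2+C\big(\|\mathcal U\|_{H^4}+\sigma Z\big)Z^2,
\]
with $C$ independent of $R$. Choose
\[
\overline Z>1+\big\|\ip\xi^4e^{|\xi|}\widehat{\mathcal U}(0)\big\|_2\exp\Big(CT\big(1+\sup_t\|\mathcal U\|_{H^4}\big)\Big),\qquad \sigma(t)=\overline Z^{-1}e^{-C\overline Zt}.
\]
A continuity argument gives $Z\le\overline Z$ on $[0,T]$. Letting $R\to\infty$, we see that $\mathcal U$ is analytic in $\theta$. So $u^\eps$ is analytic for $|\eps|<L$, and $L$ is arbitrary.
\end{proof}

\end{document}
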